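\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\title[Recursive towers over $\F_2$ and $\F_3$]{Non-existence of asymptotically good recursive towers of function fields over $\F_2$ and $\F_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the finite fields that carry an asymptotically good recursive tower of function fields. Such towers are known to exist over $\F_q$ for all $q\geq 4$. We prove that there are none over $\F_2$ and $\F_3$, with no hypothesis on the degree, the irreducibility or the ramification of the recursion. The proof combines the Hodge index theorem on a product of two curves, a count of jets at rational points and, for $q=3$, an auxiliary differential equation.
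\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with sequences of curves over a finite field $k=\F_q$ that are obtained by iterating a single equation. By a \emph{tower} over $k$ we mean a sequence $F_0\subseteq F_1\subseteq\cdots$ of function fields in one variable, each with full constant field $k$, such that the extensions $F_{n+1}/F_n$ are finite and separable and the genus $g(F_n)$ tends to infinity. If $N(F_n)$ is the number of places of degree one, the limit
$$
 \lambda=\lim_{n\to\infty}\frac{N(F_n)}{g(F_n)}
$$
exists, and the tower is called \emph{(asymptotically) good} if $\lambda>0$. Serre \cite{Se} showed by class field theory that good towers exist over every finite field. The known explicit ones, beginning with that of Garcia and Stichtenoth \cite{GS}, come from recursions. We call a tower \emph{recursive} if there are a non-zero polynomial $f$ in two variables over $k$ and elements $x_0,x_1,\ldots$, transcendental over $k$, such that
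\begin{equation}\label{eq:R}
 F_n=k(x_0,\ldots,x_n),\qquad f(x_n,x_{n+1})=0\qquad (n\geq 0). \tag{R}
\end{equation}

The question of which finite fields admit a good recursive tower goes back to these first examples. Garcia, Stichtenoth and Thomas \cite{GST} found such towers over all non-prime fields. Bassa and Ritzenthaler \cite{BR} then constructed one over every $\F_q$ with $q\neq 2,3$, leaving the two smallest fields open. We settle these two cases.

\begin{thm}\label{thm:main}
 Let $q=2$ or $q=3$. Then every recursive tower over $\F_q$ has limit $\lambda=0$.
\end{thm}

\begin{rk}
 We do not require $f$ to be irreducible, nor $[F_{n+1}:F_n]$ to equal the degree of $f$ in the second variable. Taking a product of polynomials, we may therefore let the equation in \eqref{eq:R} vary with $n$, as long as its degree stays bounded. Towers defined by iterating a correspondence on a curve of arbitrary genus, as in \cite{HP}, are covered too: it suffices to list non-constant generators of the successive copies of the function field of that curve, starting with a separating one.
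\end{rk}

Together with the existence theorem of \cite{BR}, this gives the full answer.

\begin{cor}
 A good recursive tower over $\F_q$ exists if and only if $q\geq 4$.
\end{cor}

Theorem \ref{thm:main} is proved in Section \ref{sec:towers}. It follows from a uniform version of the finiteness theorem of de Franchis, in which no recursion appears. For a curve $C$ over $k$ of genus $g(C)\geq 2$ with $N(C)$ rational points, put
$$
 r(C)=\frac{N(C)}{g(C)-1}.
$$
By a \emph{cover} we mean a non-constant separable $k$-morphism of curves. If there is a cover $Y\to C$, then $r(Y)\leq r(C)$. Our second result concerns the case of near equality.

\begin{thm}\label{thm:franchis}
 Let $q=2$ or $q=3$, and let $\lambda>0$. There is an $\varepsilon\in(0,1/2)$ with the following property. For every curve $C$ over $\F_q$ of genus at least $2$ with $r(C)\geq\lambda$ there is a number $M(C)$ such that any curve $Y$ of genus at least $2$ with
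 $$
  r(Y)\geq (1-\varepsilon)\,r(C)
 $$
 admits at most $M(C)$ covers $Y\to C$. For $q=2$ one may take $\varepsilon=1/20$ and $M(C)=40\,(2g(C)-2+3N(C))$.
\end{thm}

The point is that $M(C)$ does not depend on $Y$. The deduction in Section \ref{sec:towers} works for every $q$, so by \cite{BR} this statement is false for every $q\geq 4$. Theorem \ref{thm:franchis} is proved in Sections \ref{sec:binary} and \ref{sec:ternary}.

The paper is organized as follows. Section \ref{sec:prep} contains the notation and two elementary lemmas. In Section \ref{sec:graphs} we view covers $Y\to C$ as curves on the surface $Y\times C$. The Hodge index theorem bounds their mutual intersections from above. Over a small field, on the other hand, they have few jets to choose from at rational points, so they are often tangent to each other. For $q=2$ these two facts already conflict, as we show in Section \ref{sec:binary}. For $q=3$ they do not. In Section \ref{sec:ternary} we therefore prove that any two of our covers satisfy a fixed first order differential equation, and deduce that many of them pull back one differential to the same form. This excludes enough jets. In Section \ref{sec:towers} we find, inside any good recursive tower, curves to which Theorem \ref{thm:franchis} applies.

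We close the introduction with some comments on earlier work. The non-existence results known to us concern recursions of special shape. Lenstra \cite{Le} showed that the Kummer construction of \cite{GST} cannot work over a prime field, and Artin--Schreier recursions over small fields were studied in \cite{BGS}. The identity underlying Lenstra's proof was generalized by Beelen \cite{Be}. Differential equations attached to good towers appear in \cite{BB}, and invariant pluricanonical forms of \'etale correspondences in \cite{Kr}. Proposition \ref{prop:differential} is in the same spirit, but it assumes neither a finite ramification locus nor a completely split place. Hallouin and Perret \cite{HP} applied intersection theory on the square of a curve to recursive towers, and showed that the associated graph has at most one finite regular component. Bounding the number of covers by the Castelnuovo--Severi inequality is classical, see \cite{Ka}. Our double count is that of Plotkin's bound \cite{Pl}, applied to jets, which were used to build codes by Xing \cite{Xi}. The auxiliary function of Section \ref{sec:ternary} follows the method of Stepanov and Bombieri \cite{Bo}.

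\section{Preparatory material}\label{sec:prep}

Throughout, $k=\F_q$ has characteristic $p$, and $q$ is arbitrary unless stated otherwise. Curves are smooth, projective and geometrically connected over $k$. We write $S_C$ for the reduced divisor formed by the rational points of $C$. For an integer $\kappa$, a \emph{$\kappa$-differential} on $C$ is a rational section of the $\kappa$-th power of the canonical bundle. If $\tau\colon Y\to C$ is a cover with different divisor $R_\tau$ and $\omega\neq0$ is a $\kappa$-differential, then
\begin{equation}\label{eq:pullback}
 \dv(\tau^*\omega)=\tau^*\dv(\omega)+\kappa R_\tau .
\end{equation}

\subsection{Covers that almost preserve the ratio $r$}

Let $\tau\colon Y\to C$ be a cover of degree $d$. Rational points map to rational points, so
$$
 \tau^*S_C=S_Y+E_\tau
$$
with $E_\tau$ effective. The cover is unramified at every rational point outside the support of $E_\tau$. Together with the Hurwitz formula we get
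\begin{equation}\label{eq:monotone}
 N(Y)\leq d\,N(C),\qquad g(Y)-1\geq d\,(g(C)-1).
\end{equation}
In particular $r(Y)\leq r(C)$ if $g(C)\geq2$.

\begin{defn}
 Let $0<\varepsilon<1/2$, and let $C,Y$ be curves of genus at least $2$ with $r(C)>0$. We say that $Y$ is \emph{$\varepsilon$-close to $C$} if $r(Y)\geq(1-\varepsilon)r(C)$.
\end{defn}

For such a pair we always abbreviate
$$
 g=g(C),\qquad N=N(C),\qquad h=\frac{g(Y)-1}{g-1}.
$$

\begin{lem}\label{lem:close}
 Let $Y$ be $\varepsilon$-close to $C$ and let $\tau\colon Y\to C$ be a cover. Then
 \begin{enumerate}
  \item $(1-\varepsilon)hN\leq N(Y)\leq hN$ and $(1-\varepsilon)h\leq\deg\tau\leq h$;
  \item $\deg E_\tau\leq\varepsilon hN$ and $\deg R_\tau\leq\varepsilon h(2g-2)$.
 \end{enumerate}
\end{lem}

\begin{proof}
 Let $d=\deg\tau$. The hypothesis and \eqref{eq:monotone} give
 $$
  (1-\varepsilon)hN\leq N(Y)\leq dN\leq hN,
 $$
 which is (1). Part (2) follows, because $\deg E_\tau=dN-N(Y)$ and $\deg R_\tau=(h-d)(2g-2)$.
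\end{proof}

\subsection{Jets at rational points}

Let $P\in Y(k)$ and $\ell\geq0$. Two covers $\tau,\tau'\colon Y\to C$ have the same \emph{$\ell$-jet} at $P$ if $\tau(P)=\tau'(P)$ and $\tau^*t-\tau'^*t$ vanishes to order at least $\ell+1$ at $P$, where $t$ is a uniformizer at $\tau(P)$.

\begin{lem}\label{lem:jets}
 Let $P\in Y(k)$, $s\in C(k)$ and $\ell\geq1$. Let $\T$ be a set of covers $Y\to C$ that map $P$ to $s$ and are unramified at $P$.
 \begin{enumerate}
  \item The members of $\T$ have at most $(q-1)q^{\ell-1}$ distinct $\ell$-jets at $P$.
  \item Assume that there is a non-zero $\kappa$-differential $\omega$ on $C$, with $p\nmid\kappa$, such that $\tau^*\omega$ is the same for all $\tau\in\T$. Then they have at most $(q-1)q^{\lceil(\ell-1)/p\rceil}$ distinct $\ell$-jets at $P$.
 \end{enumerate}
\end{lem}

\begin{proof}
 Use one member of $\T$ to identify the completed local rings at $s$ and at $P$ with the same ring $k[[t]]$. Every member of $\T$ then becomes an automorphism $\gamma(t)=c_1t+c_2t^2+\cdots$ with $c_i\in k$ and $c_1\neq0$. Its $\ell$-jet is $(c_1,\ldots,c_\ell)$, which proves (1).

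 In case (2) these automorphisms lie in the group $G$ of those fixing $\omega$. Let $G_j\subseteq G$ be the subgroup defined by $\gamma(t)\equiv t \bmod t^{j+1}$. We have to bound $[G:G_\ell]$. Clearly $[G:G_1]\leq q-1$, and $[G_j:G_{j+1}]\leq q$ for $j\geq1$. Write $\omega=t^v w(t)\,\dd t^{\kappa}$ with $w$ a unit. If $\gamma(t)=t+ct^{j+1}+\cdots$ with $j\geq1$, then
 $$
  \frac{\gamma^*\omega}{\omega}=1+\bigl(v+\kappa(j+1)\bigr)c\,t^j+O(t^{j+1}).
 $$
 Hence $G_j=G_{j+1}$ unless $p$ divides $v+\kappa(j+1)$. As $p\nmid\kappa$, this singles out one residue class of $j$ modulo $p$, and that class contains at most $\lceil(\ell-1)/p\rceil$ of the integers $1,\ldots,\ell-1$.
\end{proof}

\section{Graphs of covers on a product of two curves}\label{sec:graphs}

We use the Hodge index theorem in the form of the Castelnuovo--Severi inequality \cite[Exercise V.1.9]{Ha}: if a divisor $D$ on a product of two curves has intersection numbers $d_1$ and $d_2$ with the fibers of the two projections, then $D^2\leq 2d_1d_2$.

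\begin{prop}\label{prop:contact}
 Let $Y$ be $\varepsilon$-close to $C$, and let $\tau_1,\ldots,\tau_M\colon Y\to C$ be distinct covers. Let $n_0,\ldots,n_e$ be positive integers. Assume that for all $P\in Y(k)$, $s\in C(k)$ and $0\leq\ell\leq e$, those $\tau_i$ that map $P$ to $s$ and are unramified at $P$ have at most $n_\ell$ distinct $\ell$-jets at $P$. Then
 \begin{equation}\label{eq:contact}
  (1-2\varepsilon)^2\sum_{\ell=0}^{e}\frac1{n_\ell}\ \leq\ 2+\frac{2g-2+(e+1)N}{M}.
 \end{equation}
\end{prop}

\begin{proof}
 Let $\Gamma_i\subset Y\times C$ be the graph of $\tau_i$, and let $d_i=\deg\tau_i\leq h$. We estimate
 $$
  I=\sum_{i\neq j}\Gamma_i\cdot\Gamma_j
 $$
 from both sides, the sum being over ordered pairs.

 The normal bundle of $\Gamma_i$ is the pull-back of the tangent bundle of $C$, so $\Gamma_i^2=-d_i(2g-2)$. The divisor $\sum\Gamma_i$ has intersection numbers $M$ and $\sum d_i$ with the fibers of the two projections. Therefore
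 \begin{equation}\label{eq:upper}
  I\leq(2M+2g-2)\sum_i d_i\leq hM(2M+2g-2).
 \end{equation}

 The $\Gamma_i$ are distinct irreducible curves, so all their local intersection numbers are non-negative. The contribution to $\Gamma_i\cdot\Gamma_j$ over a point $P\in Y(k)$ is the number of $\ell\geq0$ for which $\tau_i$ and $\tau_j$ have the same $\ell$-jet at $P$. Let $M_P$ be the number of $\tau_i$ that are unramified at $P$. For a given $\ell\leq e$ these fall into at most $Nn_\ell$ classes according to their $\ell$-jet. By the Cauchy--Schwarz inequality, at least $M_P^2/(Nn_\ell)-M_P$ ordered pairs of distinct covers lie in a common class. Thus
 $$
  I\geq\sum_{\ell=0}^e\ \sum_{P\in Y(k)}\left(\frac{M_P^2}{Nn_\ell}-M_P\right).
 $$
 By Lemma \ref{lem:close} each $\tau_i$ is unramified at no fewer than $(1-2\varepsilon)hN$ rational points, and $N(Y)\leq hN$. Hence
 $$
  (1-2\varepsilon)MhN\leq\sum_P M_P\leq MhN,\qquad
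  \sum_P M_P^2\geq\frac{\bigl(\sum_P M_P\bigr)^2}{N(Y)}\geq(1-2\varepsilon)^2M^2hN .
 $$
 It follows that
 $$
  I\geq(1-2\varepsilon)^2hM^2\sum_{\ell=0}^e\frac1{n_\ell}-(e+1)MhN .
 $$
 Comparing with \eqref{eq:upper} and dividing by $hM^2$ gives \eqref{eq:contact}.
\end{proof}

\section{The binary case}\label{sec:binary}

\begin{proof}[Proof of Theorem \ref{thm:franchis} for $q=2$]
 Let $\varepsilon=1/20$, let $Y$ be $\varepsilon$-close to $C$, and suppose that there are $M\geq1$ covers $Y\to C$. By Lemma \ref{lem:jets}(1), Proposition \ref{prop:contact} applies with $e=2$ and $(n_0,n_1,n_2)=(1,1,2)$. The left side of \eqref{eq:contact} is
 $$
  \frac{81}{100}\cdot\frac52=2+\frac1{40},
 $$
 so $M\leq40\,(2g-2+3N)$.
\end{proof}

For $q=3$ the bounds of Lemma \ref{lem:jets}(1) only give $\sum_{\ell\geq0}1/n_\ell=7/4$. We will have to put ourselves in the situation of Lemma \ref{lem:jets}(2).

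\section{The ternary case}\label{sec:ternary}

The results of the first two subsections hold for every $q$. For $\lambda>0$ we fix
\begin{equation}\label{eq:constants}
 n=\left\lceil 2+\frac1\lambda\right\rceil,\qquad
 J=(q-1)\binom{2n+3}{3},\qquad
 \varepsilon_1=\frac1{4+6n+4J/\lambda}.
\end{equation}
It is important that these constants depend only on $q$ and $\lambda$.

\subsection{A differential equation for pairs of covers}

\begin{prop}\label{prop:ode}
 Let $C$ be a curve of genus at least $2$ with $r(C)\geq\lambda$, let $x\in k(C)$ be a separating element, and let $0<\varepsilon\leq\varepsilon_1$. There is a non-zero polynomial $\Phi\in k[T_0,T,U]$ such that
 $$
  \Phi\left(b^*x,\ a^*x,\ \frac{\dd\, a^*x}{\dd\, b^*x}\right)=0
 $$
 for every curve $Y$ that is $\varepsilon$-close to $C$ and all covers $a,b\colon Y\to C$.
\end{prop}

\begin{proof}
 \emph{Step 1: the space of auxiliary functions.} For $0\leq j\leq J$ put $m_j=\lfloor j(2g-2)/N\rfloor$. Let $A_j$ be the vector space of $j$-differentials $\alpha$, and $B_j$ that of $(-j)$-differentials $\beta$, on $C$ such that
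 $$
  \dv\alpha\geq(m_j-n)S_C,\qquad \dv\beta\geq-(m_j+n)S_C .
 $$
 Both are spaces of sections of line bundles of degree at least $(n-1)N$. Since $g-1\leq N/\lambda$, the Riemann--Roch theorem shows that both have dimension at least $(n-1-1/\lambda)N\geq N$. So
 $$
  W=\bigoplus_{j=0}^J A_j\otimes_k B_j
 $$
 has dimension at least $(J+1)N^2$. A pair of covers $a,b\colon Y\to C$ defines a linear map $W\to k(Y)$, $\Theta\mapsto\Theta(a,b)$, by $\alpha\otimes\beta\mapsto a^*\alpha\cdot b^*\beta$.

 \emph{Step 2: the vanishing conditions.} Let $s,s'\in C(k)$, and fix uniformizers $t$ at $s$ and $t'$ at $s'$. Elements $\alpha\in A_j$ and $\beta\in B_j$ have expansions
 $$
  \alpha=t^{m_j-n}\alpha_0(t)\,\dd t^{\,j},\qquad \beta=t'^{\,-m_j-n}\beta_0(t')\,\dd t'^{\,-j}
 $$
 with power series $\alpha_0,\beta_0$. For $c\in k^\times$ define a linear map
 \begin{equation}\label{eq:local}
  W\to k[[t,\,y-c,\,z-c^{-1}]],\qquad
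  \alpha\otimes\beta\mapsto y^{-m_j-n}z^j\alpha_0(t)\beta_0(ty).
 \end{equation}
 We ask that the image of $\Theta$ have no terms of total degree at most $2n$, for every triple $(s,s',c)$. These are $N^2(q-1)\binom{2n+3}{3}=JN^2$ linear conditions. We can therefore fix a non-zero solution $\Theta\in W$. It does not depend on $Y$, $a$ or $b$.

 \emph{Step 3: the function $\varphi=\Theta(a,b)$ is zero.} Let $Y$ be $\varepsilon$-close to $C$, and suppose that $\varphi\neq0$. For non-zero $\alpha\in A_j$ and $\beta\in B_j$, formula \eqref{eq:pullback} gives
 \begin{align*}
  \dv(a^*\alpha\cdot b^*\beta)&\geq(m_j-n)(S_Y+E_a)+jR_a-(m_j+n)(S_Y+E_b)-jR_b\\
  &\geq-2nS_Y-nE_a-(m_J+n)E_b-JR_b .
 \end{align*}
 The last bound is independent of $j$, so it holds for $\dv\varphi$ as well.

 Let $S^0$ be the sum of the rational points of $Y$ outside the support of $E_a+E_b$. Let $P$ be one of them, and put $s=a(P)$, $s'=b(P)$. Both covers are unramified at $P$. So the functions
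 $$
  y=\frac{b^*t'}{a^*t},\qquad z=\frac{\dd\,a^*t}{\dd\,b^*t'}
 $$
 are units at $P$, with values $c$ and $c^{-1}$ for some $c\in k^\times$. Substituting $a^*t$, $y$ and $z$ into the image of $\Theta$ under \eqref{eq:local} yields $(a^*t)^{2n}\varphi$. By the choice of $\Theta$ this vanishes to order at least $2n+1$ at $P$, so $\varphi(P)=0$.

 Since $S_Y-S^0\leq E_a+E_b$, we conclude that
 $$
  \dv\varphi\geq S^0-3nE_a-(m_J+3n)E_b-JR_b .
 $$
 Lemma \ref{lem:close} gives $\deg S^0\geq(1-3\varepsilon)hN$. Moreover $2g-2\leq 2N/\lambda$ and $m_J\leq2J/\lambda$. By the same lemma, the right side has degree at least
 $$
  hN\bigl(1-\varepsilon(3+6n+4J/\lambda)\bigr),
 $$
 which is positive by \eqref{eq:constants}. This is impossible, and so $\varphi=0$.

 \emph{Step 4: elimination.} Let $F=k(C)$. The rule
 $$
  \alpha\otimes\beta\mapsto\bigl((\alpha\,\dd x^{-j})\otimes(\beta\,\dd x^{j})\bigr)U^j
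 $$
 embeds $W$ in the ring $(F\otimes_kF)[U]$. Step 3 says that $\Theta$ lies in the kernel of the homomorphism from this ring to $k(Y)$ given by $a^*\otimes b^*$ and $U\mapsto\dd\,a^*x/\dd\,b^*x$. The ring is a domain, as $C$ is geometrically integral, and it is integral over $(k(x)\otimes_kk(x))[U]$. Hence $\Theta$ divides a non-zero element of this subring, namely the constant term of an integral equation of least degree. Clearing denominators in that element, and writing $T=x\otimes1$ and $T_0=1\otimes x$, we obtain $\Phi$.
\end{proof}

\subsection{From the differential equation to a common differential}

\begin{prop}\label{prop:differential}
 Let $C$ and $\varepsilon$ be as in Proposition \ref{prop:ode}. Assume that the number of covers $Y\to C$ is unbounded as $Y$ runs through the curves $\varepsilon$-close to $C$. Then there are a cover $C'\to C$ and a non-zero $\kappa$-differential $\omega$ on $C'$, with $p\nmid\kappa$, such that the following holds. For every $M$ there are a curve $Y$ that is $\varepsilon$-close to $C'$ and distinct covers $\tau_1,\ldots,\tau_M\colon Y\to C'$ with
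 $$
  \tau_1^*\omega=\cdots=\tau_M^*\omega .
 $$
\end{prop}

\begin{proof}
 Let $F=k(C)$, and take $x$ and $\Phi$ as in Proposition \ref{prop:ode}. The polynomial $\Phi(x,T,U)\in F[T,U]$ is non-zero. Let $D$ be its total degree, and let $\Psi_1,\ldots,\Psi_l$, with $l\leq D$, be its irreducible factors over an algebraic closure $\overline F$.

 Let $Y$ be $\varepsilon$-close to $C$, put $L=k(Y)$, and regard covers as embeddings $\tau\colon F\to L$. At most $[F:k(x)]$ of them take a given value at $x$. So for suitable $Y$ there is an arbitrarily large finite set $\T$ of covers for which the elements $\tau(x)$ are distinct. We assume $|\T|>D^3$. Extend each $\tau\in\T$ to an isomorphism $\overline F\to\overline L$. Fix a non-zero $1$-differential $\delta$ on $Y$, and set
 $$
  u_\tau=\frac{\dd\,\tau(x)}{\delta}\in L^\times,\qquad Q_\tau=(\tau(x),u_\tau)\in L^2 .
 $$
 By Proposition \ref{prop:ode}, for every $\tau\in\T$ the plane curve
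 $$
  V_\tau\colon\quad\Phi(\tau(x),T,U/u_\tau)=0
 $$
 of degree $D$ passes through all the points $Q_{\tau'}$, $\tau'\in\T$.

 Choose one of these curves. It has an irreducible component $V$ over $\overline L$ containing more than $D^2$ of the points. By B\'ezout's theorem, $V$ is a component of every $V_\tau$. For the same reason, the polynomials of degree at most $\deg V$ that vanish at these points are exactly the scalar multiples of the equation of $V$. Since the points have coordinates in $L$, the curve $V$ has an equation with coefficients in $L$.

 The components of $V_\tau$ are defined by the polynomials $(\tau\Psi_i)(T,U/u_\tau)$. So there are an index $i$ and a subset $\T'\subseteq\T$ with $|\T'|\geq|\T|/D$ such that
 \begin{equation}\label{eq:component}
  (\tau\Psi_i)(T,U/u_\tau)\quad\text{is an equation of $V$ for all }\tau\in\T'.
 \end{equation}
 There are only finitely many indices, so one of them occurs for arbitrarily large $\T$. We fix it, and from now on consider only those $Y$ and $\T$ for which it occurs.

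 The points $Q_\tau$ have distinct first coordinates and non-zero second coordinates. Hence $V$ is neither a line $T=\mathrm{const}$ nor the line $U=0$, and at least two different powers of $U$ occur in the irreducible polynomial $\Psi_i$. Choose, once and for all, monomials $T^{\mu}U^{\nu}$ and $T^{\mu'}U^{\nu+\kappa}$ of $\Psi_i$ with $\kappa>0$. Let $c\in\overline F^{\times}$ be the coefficient of the first divided by that of the second. The corresponding quotient for the polynomial in \eqref{eq:component} is
 $$
  w=\tau(c)\,u_\tau^{\kappa}.
 $$
 It depends only on $V$. Thus $w$ lies in $L$ and is independent of $\tau\in\T'$.

 It follows that every $\tau\in\T'$ maps $F'=F(c)$ into $L$. As $L/\tau(F)$ is separable and $k$ is algebraically closed in $L$, the field $F'$ is the function field of a cover $C'\to C$, and the members of $\T'$ give distinct covers $Y\to C'$. We have $0<r(Y)\leq r(C')\leq r(C)$, so $Y$ is $\varepsilon$-close to $C'$. All these covers pull $\omega=c\,\dd x^\kappa$ back to $w\,\delta^\kappa$. Neither $C'$ nor $\omega$ depends on $Y$.

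 It remains to arrange that $p\nmid\kappa$. Suppose that $p$ divides $\kappa$. If $\dd c\neq0$, replace $\omega$ by the $(\kappa+1)$-differential $\dd c\cdot\dd x^\kappa$. Its pull-backs all equal $\dd w\cdot\delta^\kappa$, because $\dd(u_\tau^\kappa)=0$. If $\dd c=0$, then $c=c_1^p$ with $c_1\in F'$, and we replace $\omega$ by $c_1\,\dd x^{\kappa/p}$. Its pull-backs agree because their $p$-th powers do. This process ends after finitely many steps.
\end{proof}

\subsection{The proof of Theorem \ref{thm:franchis} for $q=3$}

\begin{proof}
 Put $\varepsilon=\min(\varepsilon_1,1/100)$. Suppose that no bound $M(C)$ exists for some $C$ with $r(C)\geq\lambda$. Take $C'$ and $\omega$ from Proposition \ref{prop:differential}, and apply Proposition \ref{prop:contact} to the covers $\tau_1,\ldots,\tau_M\colon Y\to C'$. By Lemma \ref{lem:jets}(2) we may take $e=7$ and
 $$
  (n_0,\ldots,n_7)=(1,2,6,6,6,18,18,18),\qquad\sum_{\ell=0}^7\frac1{n_\ell}=\frac{13}6 .
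 $$
 The left side of \eqref{eq:contact} is then at least $(49/50)^2\cdot13/6>2.08$. Since $C'$ is fixed, the right side tends to $2$ as $M\to\infty$. This is a contradiction.
\end{proof}

\begin{rk}
 For general $q$ the bounds of Lemma \ref{lem:jets}(2) give
 $$
  \sum_{\ell\geq0}\frac1{n_\ell}=1+\frac1{q-1}+\frac p{(q-1)^2}.
 $$
 This exceeds $2$ precisely when $p>(q-1)(q-2)$, that is, for $q=2$ and $q=3$. So the method stops exactly where the examples of \cite{BR} begin.
\end{rk}

\section{Recursive towers}\label{sec:towers}

In this section $(F_n)$ is a tower satisfying \eqref{eq:R} whose limit $\lambda$ is positive. We use the notation $g$, $N$ and $r$ for function fields as well as for curves. By \eqref{eq:monotone} the sequence $r(F_n)$ is non-increasing from the point where $g(F_n)\geq2$, and its limit is $\lambda$.

\subsection{Windows and their sizes}

Fix an integer $d\geq2$ that bounds the total degree of $f$. Write $x_n=y_n^{p^{e_n}}$, where $y_n\in F_n$ is not a $p$-th power in $F_n$. Then $F_n=k(y_0,\ldots,y_n)$, and $F_m/k(y_n)$ is separable for all $m\geq n$. The element $y_{n+1}$ is separable over $k(y_n)$. It is also a root of the non-zero polynomial $f(x_n,T^{p^{e_{n+1}}})$, which has at most $d$ distinct roots. The same argument applies with $n$ and $n+1$ exchanged, so
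\begin{equation}\label{eq:steps}
 [k(y_n,y_{n+1}):k(y_n)]\leq d,\qquad[k(y_n,y_{n+1}):k(y_{n+1})]\leq d .
\end{equation}

We call the fields $K_{i,j}=k(y_i,\ldots,y_j)$, $i\leq j$, \emph{windows}. Every window $K$ is contained in some $F_m$, and $F_m/K$ is separable. In particular $r(K)\geq\lambda$ whenever $g(K)\geq2$. We define the \emph{size} of $K$ as
$$
 s(K)=\lim_{m\to\infty}\frac{g(F_m)-1}{[F_m:K]},
$$
and we put $s_0=(q+1+2\sqrt q)/\lambda$.

\begin{lem}\label{lem:size}
 The size of a window is a positive real number, and the following hold.
 \begin{enumerate}
  \item If $K\subseteq K'$, then $s(K')=[K':K]\,s(K)$. In particular, extending a window by one element at either end multiplies its size by at most $d$.
  \item We have $g(K)-1\leq s(K)\leq N(K)/\lambda$.
  \item If $s(K)>s_0$, then $g(K)\geq2$.
 \end{enumerate}
\end{lem}

\begin{proof}
 By \eqref{eq:monotone} the sequence defining $s(K)$ is non-decreasing, and its terms are at least $g(K)-1$. For large $m$ they are positive, and
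 $$
  \lambda\,(g(F_m)-1)\leq N(F_m)\leq[F_m:K]\,N(K).
 $$
 This proves the existence and positivity of the limit, and (2). Part (1) follows from the definition and \eqref{eq:steps}. A function field of genus at most $1$ has at most $q+1+2\sqrt q$ places of degree one, so (2) implies (3).
\end{proof}

\begin{lem}\label{lem:many}
 Let $B>s_0$, and let $L$ be a window with $s(L)\geq B$. Suppose that at most $M$ distinct subfields $K\subseteq L$ are windows with $B\leq s(K)<dB$. Then $s(L)\leq d^{2M}B$.
\end{lem}

\begin{proof}
 Write $L=K_{a,b}$, and let $c$ be the largest index with $s(K_{c,b})\geq B$. The rational fields $K_{i,i}$ have size less than $B$. Hence $a\leq c<b$ and $s(K_{c,b})<dB$.

 For $a\leq i\leq c$, let $j(i)\leq b$ be the least $j$ with $s(K_{i,j})\geq B$, and put $K_i=K_{i,j(i)}$. Then $j(i)>i$ and $B\leq s(K_i)<dB$. Moreover $j(i)$ is non-decreasing in $i$. For $i<c$ the compositum $K_iK_{i+1}=K_{i+1}(y_i)$ is thus a window of size less than $d^2B$, so it has degree less than $d^2$ over $K_i$.

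 Now form the compositum $K_aK_{a+1}\cdots K_c=K_{a,j(c)}$ one factor at a time. Each step has degree less than $d^2$, and it has degree $1$ if the new factor has occurred before. At most $M$ distinct factors occur, so
 $$
  s(K_{a,j(c)})\leq dB\cdot d^{2(M-1)}.
 $$
 Finally, $L$ is the compositum of this field with $K_{c,b}$, and $[K_{c,b}:K_c]<d$. The claim follows.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

\begin{proof}
 Let $q=2$ or $q=3$, and suppose that $\lambda>0$. Take $\varepsilon$ from Theorem \ref{thm:franchis} for this $\lambda$. For $B>s_0$ put
 $$
  \rho(B)=\sup\{\,r(K)\ :\ K\text{ is a window with }s(K)\geq B\,\}.
 $$
 The set on the right is non-empty, because $s(F_n)\geq g(F_n)-1$ tends to infinity, and it is bounded by the Hasse--Weil inequality. The function $\rho$ is non-increasing, with a limit $\rho_\infty\geq\lambda$. Fix $B>s_0$ such that
 $$
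  (1-\varepsilon)\rho(B)<\rho_\infty .
 $$
 Then there are windows $L$ of arbitrarily large size with $r(L)>(1-\varepsilon)\rho(B)$.

 Over the finite field $k$ there are only finitely many isomorphism classes of curves $C$ with $2\leq g(C)\leq dB+1$. Let $M$ be the sum of the numbers $M(C)$ of Theorem \ref{thm:franchis} over those classes with $r(C)\geq\lambda$.

 Let $L=k(Y)$ be one of the above windows, with $s(L)\geq B$. Let $K\subseteq L$ be a window with $B\leq s(K)<dB$. By Lemma \ref{lem:size}, $K$ is isomorphic to $k(C)$ for a curve $C$ in our finite list, and
 $$
  r(Y)>(1-\varepsilon)\rho(B)\geq(1-\varepsilon)\,r(C).
 $$
 Distinct subfields $K$ isomorphic to $k(C)$ give distinct covers $Y\to C$. By Theorem \ref{thm:franchis} there are thus at most $M$ such subfields altogether. Lemma \ref{lem:many} now gives $s(L)\leq d^{2M}B$. Since $s(L)$ can be arbitrarily large, this is a contradiction. Hence $\lambda=0$.
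\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} A.~Bassa and C.~Ritzenthaler, \emph{Good recursive towers over prime fields exist}, Math. Ann. 378 (2020), 599--604.

\bibitem{Be} P.~Beelen, \emph{Graphs and recursively defined towers of function fields}, J. Number Theory 108 (2004), 217--240.

\bibitem{BB} P.~Beelen and I.~Bouw, \emph{Asymptotically good towers and differential equations}, Compos. Math. 141 (2005), 1405--1424.

\bibitem{BGS} P.~Beelen, A.~Garcia and H.~Stichtenoth, \emph{Towards a classification of recursive towers of function fields over finite fields}, Finite Fields Appl. 12 (2006), 56--77.

\bibitem{Bo} E.~Bombieri, \emph{Counting points on curves over finite fields (d'apr\`es S.~A.~Stepanov)}, S\'eminaire Bourbaki 1972/73, Exp. 430, Lecture Notes in Math. 383, Springer, 1974.

\bibitem{GS} A.~Garcia and H.~Stichtenoth, \emph{A tower of Artin--Schreier extensions of function fields attaining the Drinfeld--Vladut bound}, Invent. Math. 121 (1995), 211--222.

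\bibitem{GST} A.~Garcia, H.~Stichtenoth and M.~Thomas, \emph{On towers and composita of towers of function fields over finite fields}, Finite Fields Appl. 3 (1997), 257--274.

\bibitem{HP} E.~Hallouin and M.~Perret, \emph{Recursive towers of curves over finite fields using graph theory}, Mosc. Math. J. 14 (2014), 773--806.

\bibitem{Ha} R.~Hartshorne, \emph{Algebraic geometry}, Graduate Texts in Mathematics 52, Springer, 1977.

\bibitem{Ka} E.~Kani, \emph{Bounds on the number of non-rational subfields of a function field}, Invent. Math. 85 (1986), 185--198.

\bibitem{Kr} R.~Krishnamoorthy, \emph{Correspondences without a core}, Algebra Number Theory 12 (2018), 1173--1214.

\bibitem{Le} H.~W.~Lenstra, Jr., \emph{On a problem of Garcia, Stichtenoth, and Thomas}, Finite Fields Appl. 8 (2002), 166--170.

\bibitem{Pl} M.~Plotkin, \emph{Binary codes with specified minimum distance}, IRE Trans. Inform. Theory 6 (1960), 445--450.

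\bibitem{Se} J.-P.~Serre, \emph{Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris S\'er. I Math. 296 (1983), 397--402.

\bibitem{Xi} C.~Xing, \emph{Nonlinear codes from algebraic curves improving the Tsfasman--Vl\u{a}du\c{t}--Zink bound}, IEEE Trans. Inform. Theory 49 (2003), 1653--1657.

\end{thebibliography}

\end{document}
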